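\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\la{\lambda}
\def\del{\delta}
\def\eps{\epsilon}
\def\De{\Delta}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Minimal paths in a Weyl chamber and a short proof of the saturation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the saturation theorem of Kapovich and Millson from Littelmann's tensor product rule and elementary properties of the Bruhat order. The proof takes place in one Euclidean space and makes no use of buildings. It also lowers the saturation factor from $k_R^2$ to $k_R$ for every root system $R$.
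\end{abstract}

\section{Introduction}

Let $G$ be a connected complex reductive group with root system $R$ and root lattice $Q$. Write $V_\la$ for the irreducible representation of highest weight $\la$. The {\em saturation factor} $k_R$ is the least common multiple of the coefficients $m_i$ which appear when the highest roots of the irreducible components of $R$ are expanded in simple roots. We will prove:

\begin{thm}[Saturation theorem]\label{main}
Let $\al,\be,\ga$ be dominant weights of $G$ with $\al+\be+\ga\in Q$. If
$$
(V_{N\al}\otimes V_{N\be}\otimes V_{N\ga})^G\ne 0
$$
for some integer $N\ge 1$, then
$$
(V_{k\al}\otimes V_{k\be}\otimes V_{k\ga})^G\ne 0
$$
for every positive multiple $k$ of $k_R$.
\end{thm}

The case $k=k_R^2$ is the main theorem of M.~Kapovich and J.~Millson \cite[Theorem 1.1]{KM}. Their group is denoted $G^\vee$ and their factor is computed from the dual root system, which gives the same number (see section \ref{factors}). Since $k_R=1$ in type $A$, we recover the theorem of A.~Knutson and T.~Tao \cite{KT}:

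\begin{cor}
If $R=A_l$, the conclusion of Theorem \ref{main} holds with $k=1$.
\end{cor}

That $k_R$ should suffice in place of $k_R^2$ is recorded in \cite{BCGR} as a conjecture of Kapovich and Millson. Beyond type $A$, it was known in types $C$ \cite{BK}, $B$ \cite{HS} and $G_2$ \cite{KM2}, and a recent preprint of OpenAI \cite{O} obtains the factor $1$ in type $D$. For $F_4,E_6,E_7,E_8$ we know of no earlier proof.

The argument of \cite{KM} turns a tensor invariant into a triangle in a Euclidean building. It rescales the triangle by means of the stability and fixed point theory of Kapovich, Leeb and Millson (see \cite{KLM}), folds it into a Weyl chamber, and returns to representations through generalized LS paths. The streamlined account in \cite{BCGR} follows the same plan. Here the only input from representation theory is Littelmann's rule for ordinary LS paths, Theorem \ref{Lit}. The proof has three steps.

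\medskip
Step 1. Divide an LS path by $N$. Integrality is lost, but the path still lies in the Weyl chamber and its velocities still decrease in the Bruhat order. Perturb the three weights to make them generic.

Step 2. Among all such paths with the given data, take the one which turns as early as possible. Once its reflections off the walls of the chamber are undone, this path has exactly $\operatorname{rank}(R)$ breaks. They are Bruhat covers, and their roots are linearly independent (Theorem \ref{minimal}).

Step 3. These roots generate a lattice containing $k_RQ$. Hence, when the perturbation is removed, dilation by $k_R$ produces an LS path.

\medskip
Section \ref{prelim} fixes notation and states the results we quote. Section \ref{chains} contains three lemmas on the Bruhat order, and section \ref{folding} explains how to undo reflections off the walls. Step 2 is carried out in section \ref{minimalsection}, and Steps 1 and 3 in section \ref{last}.

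\paragraph{Relation to earlier work.}
(a) The idea of choosing an extremal object for generic data and then passing to a limit is that of the ``largest lift'' of \cite{KT}. Billiard paths, folding, and the appearance of $k_R$ through the vertices of alcoves come from \cite{KM,KLM}.

(b) The closest work is \cite[\S 2]{O}. There, in types $A$ and $D$, a Bruhat-decreasing path of maximal area is unfolded, and its breaks are shown to be covers whose roots form a basis. Theorem \ref{minimal} is a version of that statement for all root systems. Lemma \ref{unfold} and the variation of break times in Lemma \ref{independent} also have direct counterparts there.

(c) Our argument differs from \cite{O} in three ways. The initial path comes straight from Littelmann's rule, instead of from moment maps and triangles in symmetric spaces. A lexicographic minimum and Lemma \ref{diagonal} replace the area variation and the polytopes of torus orbits. Finally, Lemma \ref{singular} shows that the dilated limit is an LS path, so we need no separate construction of invariants. We use no result of \cite{KM} or \cite{O}, and we do not recover the factor $1$ in type $D$.

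\section{Definitions and notation}\label{prelim}

\subsection{Root systems and the Bruhat order}

Let $V$ be the real span of $R$ and let $r=\dim V$. We write $W$ for the Weyl group, $P\subset V$ for the weight lattice, $\De$ for the closed dominant chamber, and $\P:V\to\De$ for the map sending a point to its dominant $W$-conjugate. The {\em walls} are the fixed hyperplanes of the reflections $s_\theta$, $\theta\in R$. A point is {\em regular} if it lies on no wall. Coordinates in $V$, and the word {\em rational}, refer to the basis of simple roots. Recall that $w\la\equiv\la \pmod Q$ for $\la\in P$ and $w\in W$.

For $\mu\in\De$ the stabilizer $W_\mu$ is generated by simple reflections. We identify the orbit $W\mu$ with the set of shortest representatives of $W/W_\mu$. This gives $W\mu$ a length function $\ell$ and a Bruhat order, with least element $\mu$. A {\em cover} $\xi\gtrdot\eta$, in $W$ or in $W\mu$, is a relation $\xi>\eta$ with $\ell(\xi)=\ell(\eta)+1$. We use the subword property and the following standard facts \cite[Chapter 2]{BB}.

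\medskip
{\bf (B1)} The map $W\to W\mu$ preserves order, and it is an isomorphism if $\mu$ is regular. Every relation $\xi>\eta$ can be refined to a sequence of covers. If $\xi\gtrdot\eta$, then $\eta=s_\theta\xi$ for a positive root $\theta$, and $\eta-\xi$ is a positive multiple of $\theta$.

\medskip
{\bf (B2)} Let $s=s_\theta$ be a simple reflection. Then $\xi$ and $s\xi$ are comparable, and $\ell(s\xi)-\ell(\xi)\in\{1,0,-1\}$ is the sign of $\langle\xi,\theta^\vee\rangle$. The maps $\xi\mapsto\max(\xi,s\xi)$ and $\xi\mapsto\min(\xi,s\xi)$ preserve order (the lifting property).

\medskip
{\bf (B3)} Let $\mu$ be regular and $x\in\De$. For $\xi\in W\mu$, the orbit $W_x\xi$ has a least element $\xi^x$. It is the only element of this orbit with $x+\eps\xi^x\in\De$ for small $\eps>0$. Moreover,
$$
\xi\ge\eta\quad\Longrightarrow\quad z\xi^x\ge z\eta^x\ \hbox{ for all } z\in W_x .
$$
For $z=1$ this says that passing to shortest coset representatives preserves order. The general case follows by the subword property, since $\ell(z\xi^x)=\ell(z)+\ell(\xi^x)$ and likewise for $\eta$.

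\subsection{Paths}

A {\em billiard path of shape $\mu\in\De$} is a continuous piecewise-linear map $q:[0,1]\to V$ whose velocities belong to $W\mu$. It {\em breaks} at $t\in(0,1)$ if its one-sided derivatives $q'_-(t)$ and $q'_+(t)$ differ. Let $t_1<\dots<t_m$ be the break times, put $t_0=0$ and $t_{m+1}=1$, and let $\xi_j$ be the velocity on $[t_j,t_{j+1}]$. On this interval
\begin{equation}\label{formula}
q(t)=b_j+t\xi_j,\qquad\hbox{where}\quad b_j=q(0)+\sum_{i=1}^j t_i\del_i,\quad \del_i=\xi_{i-1}-\xi_i .
\end{equation}
We call the $\del_i$ the {\em jumps} and the $b_j$ the {\em intercepts} of $q$.

\begin{defn}
Let $\mu\in P\cap\De$ and $t\in\R$. A {\em $t$-chain} is a sequence $\eta_0\gtrdot\dots\gtrdot\eta_n$ in $W\mu$, with $n\ge0$, such that $t\eta_0\equiv\dots\equiv t\eta_n\pmod Q$. An {\em LS path} of shape $\mu$ is a billiard path $\pi$ of shape $\mu$ with $\pi(0)=0$ such that, for each break time $t$, there is a $t$-chain from $\pi'_-(t)$ to $\pi'_+(t)$.
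\end{defn}

This is Littelmann's definition. Indeed, roots are primitive in $Q$, so $t\eta\equiv ts_\theta\eta\pmod Q$ means exactly that $t\langle\eta,\theta^\vee\rangle\in\Z$. In particular, the break times of an LS path are rational.

\begin{thm}[P.~Littelmann \cite{L}]\label{Lit}
Let $\la,\mu,\nu\in P\cap\De$. For the complex semisimple Lie algebra with root system $R$, one has $V_\nu\subset V_\la\otimes V_\mu$ if and only if there is an LS path $\pi$ of shape $\mu$ such that $\la+\pi$ lies in $\De$ and ends at $\nu$.
\end{thm}

\subsection{The saturation factor}\label{factors}

The values of $k_R$ can be read from the tables in \cite{Bo}. They show that $k_R=k_{R^\vee}$:
$$
\begin{array}{|c|c|c|c|c|c|}
\hline
R & A_l & B_l,\ C_l,\ D_l & G_2,\ E_6 & F_4,\ E_7 & E_8\\ \hline
k_R & 1 & 2 & 6 & 12 & 60\\ \hline
\end{array}
$$

\begin{lem}\label{lattice}
If the roots $\theta_1,\dots,\theta_r$ form a basis of $V$, then $k_RQ\subset\Z\theta_1+\dots+\Z\theta_r$.
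\end{lem}

\begin{proof}
We may assume that $R$ is irreducible. Let $h\in V^*$ take integer values on all the $\theta_j$. We must show that $k_Rh$ takes integer values on $Q$. The point $h$ is a vertex of the arrangement of hyperplanes $\{f\in V^*: f(\theta)=n\}$, $\theta\in R$, $n\in\Z$. Hence an element of $W$ followed by a translation in the coroot lattice moves $h$ to a vertex of the fundamental alcove. These vertices are $0$ and the points $\varpi_i^\vee/m_i$, where the $\varpi_i^\vee$ are the fundamental coweights \cite[Chapter VI, \S2]{Bo}. Each $m_i$ divides $k_R$, and the claim follows.
\end{proof}

\section{Chains}\label{chains}

\subsection{Chains in a regular orbit}

In this subsection $\mu\in\De$ is regular.

\begin{lem}\label{span}
Let $w_0\gtrdot w_1\gtrdot\dots\gtrdot w_n=1$ be a chain in $W$ starting at the longest element. Then the points $w_i\mu$ affinely span $V$.
\end{lem}

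\begin{proof}
By the subword property, the $w_i$ have reduced words such that the word for $w_{i-1}$ arises from the word for $w_i$ by inserting one letter. By induction starting from $w_n$, every inserted letter lies in the group generated by the $w_i$. All simple reflections occur in $w_0$, so this group is $W$. A vector orthogonal to all the differences $w_{i-1}\mu-w_i\mu$ is fixed by all the reflections $w_{i-1}w_i^{-1}$. It is therefore fixed by $W$, and so it is zero.
\end{proof}

The next lemma says that the long diagonal of a Bruhat interval polytope is not an edge. This is known from the study of these polytopes \cite{TW,CDM}; we give a direct proof.

\begin{lem}\label{diagonal}
Suppose that $\xi>\eta$ in $W\mu$ is not a cover. Then some convex combination of the vectors $\zeta-\eta$, where $\eta<\zeta<\xi$, is a positive multiple of $\xi-\eta$.
\end{lem}

\begin{proof}
By (B1), the vectors $\zeta-\eta$ and $\xi-\eta$ have negative coordinate sums. So it is enough to show that the convex hull of the points $\zeta$ meets the line through $\xi$ and $\eta$. If it does not, there is an affine function $h$ on $V$ with
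$$
h(\xi)=h(\eta)=0,\qquad h(\zeta)<0\ \hbox{ for }\ \eta<\zeta<\xi .
$$
Take such a counterexample $(\xi,\eta,h)$ with $\ell(\xi)$ minimal, and a simple reflection $s=s_\theta$ with $s\xi<\xi$. Observe that
\begin{equation}\label{slope}
\hbox{if $\eta\le s\xi$, then $h(s\zeta)<h(\zeta)$ for all $\zeta\in W\mu$ with $s\zeta<\zeta$.}
\end{equation}
Indeed, in that case $\eta<s\xi<\xi$, so $h(s\xi)<h(\xi)$; and both $s\xi-\xi$ and $s\zeta-\zeta$ are positive multiples of $\theta$.

If $s\eta>\eta$, then (B2) gives $\eta\le s\xi$ and $s\eta\le\xi$. By (\ref{slope}) we get $0=h(\eta)<h(s\eta)\le0$, which is absurd.

Thus $s\eta<\eta$. By (B2), $s\xi>s\eta$, and this is not a cover. Let $s\eta<\zeta<s\xi$. If $s\zeta>\zeta$, then (B2) gives $\eta<s\zeta<\xi$, so $h(s\zeta)<0$. If $s\zeta<\zeta$, then (B2) gives $\eta\le\zeta<s\xi$, so $h(s\zeta)<h(\zeta)\le0$ by (\ref{slope}). Hence $(s\xi,s\eta,h\circ s)$ is a smaller counterexample.
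\end{proof}

\subsection{Chains in a singular orbit}

When $\mu$ is not regular, a cover in $W$ need not give a cover in $W\mu$. The following lemma takes care of this. Statements of this kind are familiar from the comparison of LS paths with the alcove model, cf.\ \cite{LeS}.

\begin{lem}\label{singular}
Let $\mu\in P\cap\De$ and $t\in\R$. If $u\gtrdot v$ in $W$ and $tu\mu\equiv tv\mu\pmod Q$, then there is a $t$-chain from $u\mu$ to $v\mu$.
\end{lem}

\begin{proof}
We use induction on $\ell(u)$. Choose a simple reflection $s$ with $su<u$. If $v=su$, then $u\mu=v\mu$ or $u\mu\gtrdot v\mu$, and we are done. Otherwise the lifting property gives $sv<v$ and $su\gtrdot sv$. By induction there is a $t$-chain
$$
su\mu=\eta_0\gtrdot\dots\gtrdot\eta_n=sv\mu .
$$
By (B2), the vectors $\hat\eta_j=\max(\eta_j,s\eta_j)$ decrease weakly from $u\mu$ to $v\mu$. If $s\eta_j>\eta_j$ for all $j$, they form a $t$-chain.

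If not, let $i$ be the largest index with $s\eta_i\le\eta_i$. We claim that $s\eta_i$ equals $\eta_i$ or $\eta_{i+1}$. Indeed, if $s\eta_i<\eta_i$, then $i<n$ and $\eta_i=\hat\eta_i\ge\hat\eta_{i+1}=s\eta_{i+1}$; the two sides have the same length, so they are equal. By the claim, all the vectors $t\eta_j$ and $ts\eta_j$ lie in a single coset of $Q$. Now each step from $\hat\eta_j$ to $\hat\eta_{j+1}$ is an equality or a cover, unless
$$
\hat\eta_j\gtrdot\eta_j\gtrdot\eta_{j+1}=\hat\eta_{j+1}.
$$
Inserting $\eta_j$ at such steps and deleting repetitions, we obtain the required $t$-chain.
\end{proof}

\section{Folding and unfolding}\label{folding}

In this section and the next, all paths are billiard paths of a fixed regular shape $\mu$. Such a path meets the walls at only finitely many times, and its image under $\P$ is again a billiard path of shape $\mu$.

\begin{defn}
1. A path $p$ is {\em monotone} if it lies in $\De$ and $p'_-(t)\ge p'_+(t)$ for all $t\in(0,1)$.

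2. A triple $(x,\xi,\eta)\in V\times W\mu\times W\mu$ is {\em admissible} if $g\xi\ge g\eta$ for every $g\in W$ with $gx\in\De$. A path $q$ in $V$ is {\em admissible} if the triple $(q(t),q'_-(t),q'_+(t))$ is admissible for all $t\in(0,1)$.
\end{defn}

Admissibility of a triple is $W$-invariant. It is also an {\em open condition on $x$}, because for $x'$ near $x$ the inclusion $gx'\in\De$ forces $gx\in\De$. In particular, an admissible path stays admissible when its break times are moved slightly. We will therefore minimize among monotone paths and perturb among admissible ones.

\begin{lem}\label{unfold}
1. If $q$ is admissible, then $\P q$ is monotone.

2. If $p$ is monotone, then $p=\P q$ for an admissible path $q$ with $q(0)=p(0)$.
\end{lem}

\begin{proof}
1. Put $p=\P q$ and $x=p(t)$. Choose $g,g'\in W$ so that $p=gq$ just before $t$ and $p=g'q$ just after $t$. Then $g'g^{-1}\in W_x$. Since $p$ stays in $\De$, (B3) gives
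$$
p'_+(t)=(gq'_+(t))^x\le gq'_+(t)\le gq'_-(t)=p'_-(t).
$$

2. Let $p$ have break times $t_i$, break-points $x_i=p(t_i)$ and velocities $\xi_0>\dots>\xi_m$. Choose $z_i\in W_{x_i}$ with $\xi_{i-1}=z_i\,\xi_{i-1}^{x_i}$, and set $q=z_1\cdots z_i\,p$ on $[t_i,t_{i+1}]$. Then $q$ is continuous, $q(0)=p(0)$ and $\P q=p$. Since $p$ stays in $\De$, we have $\xi_i=\xi_i^{x_i}$. So the triple of $q$ at time $t_i$ is $W$-conjugate to $(x_i,\xi_{i-1}^{x_i},\xi_i^{x_i})$. The latter is admissible by (B3), because $gx_i\in\De$ only for $g\in W_{x_i}$.
\end{proof}

\section{Minimal paths}\label{minimalsection}

\begin{defn}
A triple $(\la,\mu,\nu)\in\De^3$ is {\em generic} if $\mu$ is regular and rational, and the $2r$ coordinates of $\la$ and $\nu$, together with $1$, are linearly independent over $\Q$.
\end{defn}

Generic triples are dense in $\De^3$. The heart of the proof is the following statement.

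\begin{thm}\label{minimal}
Let $(\la,\mu,\nu)$ be generic, and suppose that some monotone path of shape $\mu$ runs from $\la$ to $\nu$. Then there is such a path $p$ with the following properties.

1. At each break, $p'_-(t)\gtrdot p'_+(t)$.

2. We have $p=\P q$, where $q$ starts at $\la$ and has exactly $r$ breaks, and the jumps of $q$ are multiples of roots $\theta_1,\dots,\theta_r$ which form a basis of $V$.
\end{thm}

We first choose $p$. A monotone path starting at $\la$ is determined by the amounts of time $a_\xi\ge0$ which it spends with each velocity $\xi\in W\mu$. The vectors $(a_\xi)$ of the monotone paths from $\la$ to $\nu$ form a compact set, namely a finite union of polytopes, one for each chain in $W\mu$. List $W\mu$ in order of nonincreasing length, and let $p$ be the path whose vector $(a_\xi)$ is {\em lexicographically smallest}.

Let $q$ be an admissible path with $\P q=p$ and $q(0)=\la$. We use the notation $t_j,\xi_j,\del_j,m$ of (\ref{formula}) for $q$. Let $F$ be the finite set of times at which $q$ breaks or meets a wall. Minimality enters only through the next lemma.

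\begin{lem}\label{early}
Let $\tilde q$ be an admissible path with $\tilde q(1)=q(1)$. If $\tilde q$ agrees with $q$ on $[0,\tau]$ and breaks at $\tau$, then $\tau\in F$.
\end{lem}

\begin{proof}
By Lemma \ref{unfold}, $\tilde p=\P\tilde q$ is a monotone path from $\la$ to $\nu$. It agrees with $p$ on $[0,\tau]$. If $\tau\notin F$, then $p$ has a constant velocity $\xi$ near $\tau$, whereas $\tilde p$ breaks at $\tau$. After time $\tau$, the velocities of $p$ are $\le\xi$ and those of $\tilde p$ are $<\xi$. So the two paths spend equal times with each velocity listed before $\xi$, and $\tilde p$ spends less time with $\xi$. This contradicts the choice of $p$.
\end{proof}

\begin{lem}\label{independent}
The jumps $\del_1,\dots,\del_m$ form a basis of $V$. The break-points of $q$ are regular, and no point of $q$ lies on two walls.
\end{lem}

\begin{proof}
Suppose that $\sum c_i\del_i=0$ is a nontrivial relation. We may assume that its first nonzero coefficient $c_l$ is positive. Keep the starting point and the velocities of $q$, and replace each $t_i$ by $t_i-\eps c_i$. For all small $\eps>0$ the new path is admissible, and by (\ref{formula}) it ends at $q(1)$. It follows $q$ until the time $t_l-\eps c_l$, when it breaks. Since $F$ is finite, this contradicts Lemma \ref{early}. Hence the jumps are linearly independent, and $m\le r$.

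The vectors $\xi_j$ and $\del_j$ are rational, and $q(1)\in W\nu$. By (\ref{formula}), the coordinates of $\nu$ lie in the $\Q$-span of $1,t_1,\dots,t_m$ and the $r$ coordinates of $\la$. By genericity this span has dimension at least $2r+1$. Therefore $m=r$, and these $2r+1$ numbers are linearly independent over $\Q$. It follows that no nonzero rational linear form vanishes at any of the points
$$
q(t_j)=\la+t_1\del_1+\dots+t_j\del_j+t_j\xi_j,\qquad 0\le j\le r .
$$
In particular, these points are regular. If $q(t)$ lay on two walls, with $t\in[t_j,t_{j+1}]$, then a nonzero rational combination of the two coroots would vanish on both $q(t)$ and $\xi_j$. It would then vanish at $q(t_j)$, which is impossible.
\end{proof}

\begin{lem}\label{cover}
Let $1\le j\le r$, and let $g\in W$ be the unique element with $gq(t_j)\in\De$. Then $g\xi_{j-1}\gtrdot g\xi_j$.
\end{lem}

\begin{proof}
By admissibility, $g\xi_{j-1}>g\xi_j$. Suppose that this is not a cover. Take any $\zeta\in W\mu$ with $g\xi_{j-1}>g\zeta>g\xi_j$, and expand
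$$
\zeta-\xi_j=c_1\del_1+\dots+c_r\del_r .
$$
Put $\tilde t_i=t_i-\eps c_i$. Let $\tilde q$ be the path starting at $\la$ whose velocities and break times are
$$
\xi_0,\dots,\xi_{j-1},\ \zeta,\ \xi_j,\dots,\xi_r
\qquad\hbox{and}\qquad
\tilde t_1,\dots,\tilde t_j,\ \tilde t_j+\eps,\ \tilde t_{j+1},\dots,\tilde t_r .
$$
The triples $(q(t_j),\xi_{j-1},\zeta)$ and $(q(t_j),\zeta,\xi_j)$ are admissible, so $\tilde q$ is admissible for all small $\eps>0$. By (\ref{formula}),
$$
\tilde q(1)-q(1)=\eps(\zeta-\xi_j)-\eps\sum_i c_i\del_i=0 .
$$
If the first nonzero entry $c_l$ of $(c_1,\dots,c_j)$ were positive, then $\tilde q$ would follow $q$ until the time $t_l-\eps c_l$ and break there. As before, this contradicts Lemma \ref{early}.

Thus $(c_1,\dots,c_j)\le0$ in the lexicographic order, for every choice of $\zeta$. This inequality is preserved by convex combinations. But by Lemma \ref{diagonal}, some convex combination of the vectors $\zeta-\xi_j$ equals $c\,\del_j$ with $c>0$. Its first $j$ coefficients are $(0,\dots,0,c)$, a contradiction.
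\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
By Lemma \ref{cover} and (B1), each $\del_j$ is a multiple of a root. Together with Lemma \ref{independent}, this proves Part 2. Lemma \ref{cover} also gives Part 1 at the times $t_j$. At any other break time $t$ of $p$, the path $q$ crosses a single wall without breaking. Then $p'_-(t)$ and $p'_+(t)$ differ by the simple reflection which fixes $p(t)$, so they form a cover by (B2).
\end{proof}

\section{Proof of the saturation theorem}\label{last}

Since $\al+\be+\ga\in Q$, the center of $G$ acts trivially on the tensor products in Theorem \ref{main}. So we may assume that $G$ is semisimple. Put $\la=\al$ and $\mu=\be$, and let $\nu$ be the highest weight of $V_\ga^*$. Then
$$
\nu\equiv\la+\mu\pmod Q,\qquad V_{N\nu}\subset V_{N\la}\otimes V_{N\mu},
$$
and we have to show that $V_{k\nu}\subset V_{k\la}\otimes V_{k\mu}$.

\medskip
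{\bf Passing to generic triples.}
Theorem \ref{Lit}, followed by division by $N$, gives a billiard path in $\De$ from $\la$ to $\nu$ whose velocities decrease in $W\mu$. Their shortest representatives decrease in $W$. Extend these to a maximal chain $w_0\gtrdot\dots\gtrdot w_d=1$, and let $\Sigma$ be the simplex $\{a_i\ge0,\ \sum a_i=1\}$ in $\R^{d+1}$.

To each $(\la',\mu',a')\in V\times\De\times\Sigma$ associate the path which starts at $\la'$ and moves with velocity $w_i\mu'$ for time $a'_i$, for $i=0,\dots,d$ in turn. Our path corresponds to a point $(\la,\mu,a)$. Let $U$ be the open subset of $V\times\Int\De\times\Int\Sigma$ where the associated path lies in $\Int\De$. These paths are monotone. Adding a small regular dominant vector to $\la$ moves our path into $\Int\De$, so $(\la,\mu,a)$ lies in the closure of $U$. By Lemma \ref{span}, the map
$$
U\to V^3,\qquad(\la',\mu',a')\mapsto\Bigl(\la',\ \mu',\ \la'+\sum_i a'_iw_i\mu'\Bigr)
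$$
is a submersion, so its image is open. The image therefore contains a sequence of generic triples $(\la_n,\mu_n,\nu_n)$ converging to $(\la,\mu,\nu)$. Let $p_n=\P q_n$ be the paths which Theorem \ref{minimal} provides for these triples.

\medskip
{\bf Passing to the limit.}
The combinatorial data of $p_n$ and $q_n$ range over a finite set, and the numerical data are bounded. After passing to a subsequence we may therefore assume the following.

\begin{itemize}
\item The velocities of $p_n$ are $u_0\mu_n,\dots,u_m\mu_n$ for a fixed chain $u_0\gtrdot\dots\gtrdot u_m$ in $W$. Its break times converge to $\tau_1\le\dots\le\tau_m$, and its intercepts converge to $b_0,\dots,b_m$.
\item The roots $\theta_1,\dots,\theta_r$ attached to $q_n$ do not depend on $n$, and the vectors $t_j\del_j$ of $q_n$ converge to $c_j\theta_j$, with $c_j\in\R$. The last velocity of $q_n$ is $w\mu_n$ and its endpoint is $g\nu_n$, for fixed $w,g\in W$.
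\end{itemize}

The paths $p_n$ converge to a billiard path $p$ of shape $\mu$ which runs in $\De$ from $\la$ to $\nu$. With $\tau_0=0$ and $\tau_{m+1}=1$, we have $p(t)=b_i+tu_i\mu$ on $[\tau_i,\tau_{i+1}]$, and
\begin{equation}\label{difference}
b_i-b_{i-1}=\tau_i(u_{i-1}\mu-u_i\mu),\qquad 1\le i\le m .
\end{equation}
Since $p_n=\P q_n$, each intercept of $p_n$ is $W$-conjugate to an intercept of $q_n$. Hence each $b_i$ is $W$-conjugate to one of the points
\begin{equation}\label{intercepts}
\la+c_1\theta_1+\dots+c_l\theta_l,\qquad 0\le l\le r .
\end{equation}

\medskip
{\bf Integrality.}
In the limit, formula (\ref{formula}) for $q_n(1)$ becomes
$$
c_1\theta_1+\dots+c_r\theta_r=g\nu-\la-w\mu .
$$
The right-hand side belongs to $Q$. By Lemma \ref{lattice}, all the numbers $kc_j$ are integers. So $k$ times each of the points (\ref{intercepts}) lies in the coset $k\la+Q$. This coset is $W$-invariant, and therefore it contains every $kb_i$. Now (\ref{difference}) yields
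$$
\tau_i\,u_{i-1}(k\mu)\equiv\tau_i\,u_i(k\mu)\pmod Q .
$$
By Lemma \ref{singular}, there is a $\tau_i$-chain from $u_{i-1}(k\mu)$ to $u_i(k\mu)$. If $t$ is a break time of $p$, we join these chains for all $i$ with $\tau_i=t$ and obtain a $t$-chain from $kp'_-(t)$ to $kp'_+(t)$.

Thus $\pi=kp-k\la$ is an LS path of shape $k\mu$, and $k\la+\pi$ lies in $\De$ and ends at $k\nu$. Theorem \ref{Lit} gives $V_{k\nu}\subset V_{k\la}\otimes V_{k\mu}$, which proves Theorem \ref{main}. \qed

\begin{rem}
The argument works for any positive integer $k$ which annihilates the finite group $Q/\sum\Z\theta_j$. If $R$ is irreducible, the proof of Lemma \ref{lattice} shows that every character of this group has order $1$ or one of the $m_i$, so the exponent of the group is at most $6$. Hence, for irreducible $R$, each triple in Theorem \ref{main} has an invariant for some $k\le6$ depending on the triple.
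\end{rem}

\end{document}
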